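\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\KK}{\mathbb K}\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}\newcommand{\cN}{\mathcal N}
\newcommand{\sA}{\mathsf A}\newcommand{\sR}{\mathsf R}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}
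\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\dv}{div}

\title[Decomposition of $F$-split varieties]{The decomposition of $F$-split varieties with nef anticanonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a globally $F$-split projective pair with strongly $F$-regular singularities, in any characteristic $p>0$, such that $-(K_X+\Delta)$ is nef. We prove that a finite cover of $X$ is the product of primitive $K$-trivial varieties and of a bundle over an abelian variety, whose fiber is rationally chain connected and whose structure group is a torus. This is the counterpart of the structure theorem of Cao--H\"oring and Matsumura--Wang, and of the Beauville--Bogomolov decomposition in the birational form given to it by Koll\'ar and Larsen.
\end{abstract}

\maketitle
\tableofcontents

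\section{Introduction}

\subsection{Historical motivation}

A complex projective manifold with nef anticanonical class is taken apart in three stages. First, its Albanese morphism is locally trivial \cite{Cao}. Second, its maximal rationally connected fibration is locally trivial, over a base with numerically trivial canonical class \cite{CH}. Third, an \'etale cover of this base is a product of an abelian variety, Calabi--Yau manifolds and hyperk\"ahler manifolds \cite{Bog,Bea}. All three stages extend to klt singularities \cite{HP,MW}.

The factors of the third stage can be recognized without holonomy. Koll\'ar and Larsen showed that a dominant rational map from a $K$-trivial variety to a non-uniruled one always comes from a product decomposition of a cover \cite{KL}. The Calabi--Yau and hyperk\"ahler factors have no such map to a variety of intermediate dimension \cite{LP}.

In characteristic $p$, Patakfalvi and Zdanowicz carried out the first stage for globally $F$-split varieties with trivial log canonical class, and showed that their statement fails without $F$-splitting \cite{PZ}. They call it the \emph{weak} Beauville--Bogomolov decomposition, because it leaves the non-abelian factor untouched. The goal of this article is to decompose that factor.

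\subsection{List of the results}

We work over an algebraically closed field $k$ of characteristic $p>0$. There is no restriction on $p$ or on the dimension. For a strongly $F$-regular, globally $F$-split pair with $-(K_X+\Delta)$ nef, we prove the following.
\begin{itemize}
\item A separable rational fibration over a non-uniruled variety becomes a locally trivial morphism on a finite cover. It becomes a product if $K_X+\Delta\equiv0$ (Theorem \ref{thm:splitting_intro}).
\item A finite cover is a bundle with rationally chain connected fiber over a $K$-trivial variety (Theorem \ref{thm:rcc}).
\item A further cover of the base is the product of an abelian variety and of factors having the property of Koll\'ar and Larsen. The bundle is pulled back from the abelian variety (Theorem \ref{thm:main}).
\end{itemize}

\subsection{The smooth case}

Singular factors and inseparable covers cannot be avoided, even for smooth $X$ \cite[Section 13]{PZ}. So we use the following terms.

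A \emph{$K$-trivial variety} is a globally $F$-split, strongly $F$-regular projective variety with $K\equiv0$. A finite purely inseparable morphism $\pi\colon Y\to X$ of normal varieties is \emph{crepant} if $K_Y\sim\pi^*K_X$. An \emph{admissible cover} is a composition of quasi-\'etale covers and crepant purely inseparable ones. As in \cite{PZ}, $\widehat q(X)$ is the largest dimension of the Albanese variety of a quasi-\'etale cover of $X$. If $S$ is a semi-abelian variety whose maximal torus $T$ acts on $R$, then $R\times^TS$ is the associated $R$-bundle over the abelian variety $S/T$.

\begin{theorem}[\textsc{Smooth case of the decomposition}]\label{thm:smooth}
Let $X$ be a smooth projective globally $F$-split variety with $-K_X$ nef. Then there is an admissible cover
\[(R\times^TS)\times V_1\times\dots\times V_s\longrightarrow X\]
such that
\begin{enumerate}
\item $R$ is rationally chain connected, globally $F$-split and strongly $F$-regular,
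\item $S$ is a semi-abelian variety whose maximal torus $T$ acts on $R$, and
\item each $V_i$ is $K$-trivial with $\widehat q(V_i)=0$, and every variety $Z$ with $0<\dim Z<\dim V_i$ that is rationally dominated by an admissible cover of $V_i$ is uniruled.
\end{enumerate}
If $X$ is weakly ordinary with $K_X\sim0$, the cover has the form $B\times V_1\times\dots\times V_s$, with $B$ an abelian variety.
\end{theorem}

The torus is needed: take $\PP(\cO\oplus\cP)$ over an ordinary elliptic curve, with $\cP$ non-torsion of degree zero.

\subsection{Statements for singular varieties}

A \emph{fibration} is a dominant rational map $f\colon X\dashrightarrow Z$ such that $k(Z)$ is algebraically closed in $k(X)$. For a finite extension $\lambda$ of $k(Z)$, we write $X[\lambda]$ for the normalization of $X$ in $k(X)\lambda$.

\begin{definition}
A fibration $f$ is \emph{crepant} if it is separable and $X[k(Z)^{1/p^l}]\to X$ is crepant for every $l$. A $K$-trivial variety $V$ of positive dimension is \emph{primitive} if $\widehat q(V)=0$ and no admissible cover of $V$ has a crepant fibration with $0<\dim Z<\dim V$.
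\end{definition}

Crepant fibrations play the role of algebraically integrable foliations whose normal sheaf has trivial determinant.

\begin{theorem}[\textsc{Decomposition theorem}]\label{thm:main}
Let $(X,\Delta)$ be a globally $F$-split, strongly $F$-regular projective pair such that $-(K_X+\Delta)$ is $\QQ$-Cartier and nef. Then there is an admissible cover $\pi\colon Y\to X$ with
\[(Y,\pi^*\Delta)\cong\big((R,\Delta_R)\times^TS\big)\times V_1\times\dots\times V_s,\]
where
\begin{enumerate}
\item $(R,\Delta_R)$ satisfies the same assumptions and $R$ is rationally chain connected,
\item $S$ is a semi-abelian variety whose maximal torus $T$ acts on $(R,\Delta_R)$, and
\item the $V_i$ are primitive $K$-trivial varieties.
\end{enumerate}
One can take $T$ trivial if $K_X+\Delta\equiv0$ or if $k=\overline{\mathbb F}_p$.
\end{theorem}

\begin{theorem}[\textsc{Splitting of fibrations}, Proposition \ref{prop:criteria} and Theorem \ref{thm:splitting}]\label{thm:splitting_intro}
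Let $(X,\Delta)$ be as in Theorem \ref{thm:main}, and let $f\colon X\dashrightarrow Z$ be a crepant fibration, for example a separable fibration with $Z$ not uniruled. Then $k(Z)$ has a finite extension $\lambda$ with a $K$-trivial model $Z'$, such that $X[\lambda]\to X$ is admissible and $X[\lambda]\to Z'$ is a Zariski locally trivial morphism. If $K_X+\Delta\equiv0$, it is the projection of a product.
\end{theorem}

\begin{remark}
Two parts of the complex theorem are not proved here. We do not show that the primitive factors are simply connected, and we do not sort them into a Calabi--Yau and a symplectic type.
\end{remark}

\begin{remark}
\textsc{Historical remarks (in characteristic $p$):} The results of \cite{PZ} on the Albanese morphism were extended to nef anticanonical class by Ejiri \cite{Eji23} and Y.~Zhang \cite{Zha}. Both also treat a given morphism to a smooth projective base with nef relative anticanonical class. Ejiri--Patakfalvi \cite{EP} and Fan--Zhang \cite{FZ} study morphisms to abelian varieties without $F$-splitting. Jovinelly, Lehmann and Riedl proved that globally $F$-regular varieties are rationally chain connected \cite{JLR}, and we rely on their results about tangent sheaves of $F$-split varieties. In our situation the fibration has to be constructed, it is at first only rational, and no smooth or minimal model of its base is available. Neither is the theorem of Graber--Harris--Starr, since the fibers are not known to be separably rationally connected.
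\end{remark}

\subsection{Outline of the proof}

A crepant fibration carries a relative Frobenius splitting. This shows that its general fibers are strongly $F$-regular and pairwise disjoint (Section \ref{sec:fibrations}). We then follow the plan of \cite{Cao,PZ}: the direct images of an ample line bundle are strongly semistable on curves (Section \ref{sec:semistable}), so the fibration is associated to a torsor. The structure group preserves a Frobenius splitting, and this makes its identity component diagonalizable (Section \ref{sec:group}). After a cover, the section ring of $X$ is therefore a Segre product, which produces the model $Z'$ (Section \ref{sec:splitting}).

To find the rationally chain connected factor, we do not start from the maximal rationally chain connected fibration. We show that the positive part of the tangent sheaf defines a crepant fibration, split it, and only then produce rational curves (Section \ref{sec:rcc}).

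\section{General preliminaries}

\subsection{Base field and notation}

Until Section \ref{sec:decomposition} we assume that $k$ is uncountable. This is harmless. The statements used in Section \ref{sec:decomposition} have hypotheses that are stable under enlarging $k$, and their conclusions descend by spreading out and specializing.

Throughout, $X$ is a normal projective variety of dimension $n$ with function field $\KK$, and $\Fr$ is the Frobenius morphism. An open subset is \emph{big} if its complement has codimension at least two. A fibration is \emph{almost holomorphic} if it restricts to a proper morphism between dense open subsets. By Zariski's main theorem, this means that the closures of its general fibers are pairwise disjoint.

Degrees and slopes on $X$ and on its finite covers are taken with respect to a fixed ample divisor $H$. We write $\cG^+$ for the largest term of the Harder--Narasimhan filtration of $\cG$ with only positive slopes. Tensor products of strongly semistable sheaves are strongly semistable modulo torsion, by \cite[Theorem 6.1]{Lan04} applied on an alteration.

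For a bundle $E$ on a curve, $L_{\max}(E)$ and $L_{\min}(E)$ are the values of $p^{-\nu}\mu_{\max}(\Fr^{\nu*}E)$ and $p^{-\nu}\mu_{\min}(\Fr^{\nu*}E)$ for $\nu\gg0$. For such $\nu$ the Harder--Narasimhan factors are strongly semistable \cite[Theorem 2.7]{Lan04}. The invariant $L_{\min}$ is additive in tensor products, and it does not decrease along generically surjective maps.

\subsection{$F$-splittings}

\begin{setting}\label{set}
Let $q=p^e$. Let $\sigma\colon\KK\to\KK$ be an additive map preserving $\cO_X$, with $\sigma(h^qg)=h\sigma(g)$ and $\sigma(1)=1$. Its divisor is the effective $\QQ$-divisor $\Theta$ such that $\sigma(s^{-1}\cdot)$ is regular exactly where $\dv s\le(q-1)\Theta$. It satisfies $(q-1)(K_X+\Theta)\sim0$. Let $0\le N\le\Theta$ be a nef $\QQ$-divisor such that $(q-1)N$ is Cartier and $(X,\Theta-N)$ is strongly $F$-regular.

A \emph{chart} is an affine open set $\Spec\sA$ with an equation $s$ of $(q-1)N$. On a chart we put $\phi=\sigma(s^{-1}\cdot)$. Strong $F$-regularity means that
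\begin{equation}\label{eq:SFR}
\phi^j(c\sA)=\sA\quad\text{for all }0\ne c\in\sA\text{ and }j\gg0 .
\end{equation}
\end{setting}

A pair as in Theorem \ref{thm:main} leads to this setting. Indeed, a splitting of the pair has divisor $\Theta\ge\Delta$, and we take $N=t(\Theta-\Delta)$, with $t\le1$ close to $1$ and such that the Cartier index of $N$ is prime to $p$. Then we replace $\sigma$ by an iterate. If $K_X+\Delta\equiv0$, then $N=0$. \emph{From now on $X$ is as in Setting \ref{set}.}

\subsection{Admissible covers}

The formula $\Tr(g)=\sigma^j(g^{q^j})$, for $j\gg0$, defines a $\KK$-linear retraction $\Tr\colon\KK^{\rm perf}\to\KK$.

\begin{lemma}\label{lem:covers}
\begin{enumerate}
\item {\rm(\cite[Lemma 3.1]{JLR})} Let $\pi\colon Y\to X$ be finite and purely inseparable, with $Y$ normal. Then $K_Y-\pi^*K_X$ has non-negative degree, and degree zero exactly when $\pi$ is crepant. In that case $\Tr$ generates $\mathcal Hom(\pi_*\cO_Y,\cO_X)$, so locally
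\begin{equation}\label{eq:dual}
\cO_Y=\{g\in k(Y)\mid\Tr(g\cO_Y)\subseteq\cO_X\}.
\end{equation}
\item An admissible cover $\pi\colon Y\to X$ is as in Setting \ref{set}, with divisors $\pi^*\Theta$ and $\pi^*N$.
\item If $\dv w=\ell D$ for a prime $\ell$ and a Weil divisor $D$, then the normalization of $X$ in $\KK(w^{1/\ell})$ is an admissible cover.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\Tr$ is a non-zero section of $\mathcal Hom(\pi_*\cO_Y,\cO_X)=\pi_*\cO_Y(K_Y-\pi^*K_X)$.

(2) The quasi-\'etale case is \cite[Lemma 11.1]{PZ}. In the crepant case, define $\sigma_Y$ by
\[\Tr(h\,\sigma_Y(g))=\sigma(\Tr(h^qg))\quad\text{for all }h\in k(Y).\]
By \eqref{eq:dual} its divisor is at least $\pi^*\Theta$, hence equal to $\pi^*\Theta$ for degree reasons. The function $\sigma_Y(1)$ is a constant of trace $1$, so it is $1$. Choose $j$ with $k(Y)^{q^j}\subseteq\KK$. If $\Tr(g)=1$, then $\Tr(h\sigma_Y^j(g))=\sigma^j(h^{q^j})=\Tr(h)$ for all $h$, so $\sigma_Y^j(g)=1$.

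On a chart write $\phi^j=\sigma^j(s_j^{-1}\cdot)$. Given $0\ne c\in\cO_Y$, use \eqref{eq:SFR} to find $l$ and $g\in c^{q^j}\sA$ with $\phi^l(g)=s_j$. Then $\Tr(s_j^{-1}\phi_Y^l(g))=1$, and so $\phi_Y^{j+l}(g)=1$. This gives \eqref{eq:SFR} on $Y$.

(3) For $\ell\neq p$ the cover is quasi-\'etale. For $\ell=p$ it is trivial, or it is the normalization of a $\mu_p$-torsor over the smooth locus. In the latter case $K_Y-\pi^*K_X$ is minus the conductor, and (1) applies.
\end{proof}

\subsection{Foliations}

A foliation is a saturated subsheaf $\cF\subseteq\cT_X$ closed under brackets and $p$-th powers. Let $\pi\colon X^{\cF}\to X$ be the normalization of $X$ in $(\KK^{\cF})^{1/p}$. Over a big open set there is an exact sequence \cite{Eke}
\begin{equation}\label{eq:foliation}
0\to\cH\to\cT_{X^\cF}\to\pi^*\cF\to0,\qquad\Fr^*\cH\cong\pi^*(\cT_X/\cF).
\end{equation}

\begin{proposition}[{\cite[Section 3]{JLR}}]\label{prop:JLR}
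\begin{enumerate}
\item Every foliation has $\deg(\cT_X/\cF)\ge0$, with equality exactly when $X^\cF\to X$ is crepant.
\item Semistable sheaves on $X$ are strongly semistable.
\item $\cT_X^+$ is a foliation, and $\cT_X/\cT_X^+$ is semistable of degree zero.
\end{enumerate}
\end{proposition}

\begin{proof}
We include the short argument. Point (1) follows from \eqref{eq:foliation} and Lemma \ref{lem:covers}. For (2), use induction on the rank. Suppose $E$ is semistable and $W\subsetneq\Fr^*E$ is the maximal destabilizing subsheaf. The vector fields preserving $W$ under the canonical connection form a foliation $\cF\ne\cT_X$. Then $\cT_X/\cF$ embeds into $\mathcal Hom(W,\Fr^*E/W)$, whose slopes are negative by induction. This contradicts (1).

By (2), the maps from $\bigwedge^2\cT_X^+$ and $\Fr^*\cT_X^+$ to $\cT_X/\cT_X^+$ vanish, so $\cT_X^+$ is a foliation. The quotient has no positive slope, and it has non-negative degree by (1).
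\end{proof}

\subsection{Numerically trivial Weil divisors}

\begin{lemma}\label{lem:Weil}
Let $D$ be a Weil divisor on $X$, and let $\Xi$ be a countable union of closed subsets of codimension at least two. Assume that $D\cdot C=0$ for every complete curve $C\subseteq X_{\rm reg}\setminus\Xi$ through a very general point. Then a positive multiple of $D$ lies in $\Pic^0(X)$.
\end{lemma}

\begin{proof}
We may assume that $n\ge2$ and that $H$ is very ample. Two-dimensional strongly $F$-regular local rings are rational, so they have finite class group \cite[Proposition 17.1]{Lip}. Hence the restriction of $D$ to a very general linear surface section is $\QQ$-Cartier. It is numerically trivial by the assumption, so its multiples form a bounded family.

We show by induction on $n$ that the sheaves $\cO_X(jD)$ form a bounded family. Let $n\geq 3$, and let $Y$ be a very general hyperplane section, so that $\cO_X(jD)|_Y=\cO_Y(jD)$ for all $j$. These sheaves are reflexive and bounded. So there are $c$ and $t_0$ such that, for all $j$,
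\[\sum_{t\in\mathbb Z}h^1(Y,jD+tH)\le c<h^0(Y,jD+t_0H).\]
As $h^1(X,jD+tH)=0$ for $t\ll0$, the restriction sequences give $h^1(X,jD+tH)\le c$ for all $t$. Hence $|jD+t_0H|\ne\emptyset$. Effective divisors of fixed degree are bounded, which completes the induction.

So a multiple of $D$ is algebraically trivial as a Weil divisor. It thus lies in the image of a homomorphism $J(k)\to\Cl(X)$, where $J$ is an abelian variety and the map is given by a divisor on $J\times X$. For $x\in X$, the kernel of $J(k)\to\Cl(\cO_{X,x})$ is a constructible, hence closed, subgroup. It contains the divisible group $J(k)_{\rm tors}$, because $\Cl(\cO_{X,x})$ has finite torsion \cite{Pol}. So it is all of $J(k)$, and $D$ is $\QQ$-Cartier. By the Hodge index theorem $D\equiv0$, and the lemma follows.
\end{proof}

\section{Crepant fibrations}\label{sec:fibrations}

Let $f\colon X\dashrightarrow Z$ be a fibration, and put $\kappa=k(Z)$ and $\eta=\Spec\kappa$. By flattening, we choose $Z$ normal and projective so that the graph of $f$ is equidimensional over $Z$. Then every vertical prime divisor of $X$ dominates a divisor of $Z$, and preimages of subsets of codimension at least two have codimension at least two.

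Suppose that $\sigma(\kappa)\subseteq\kappa$. Choose bases $b_i$ and $b_i'$ of $\kappa$ over $\kappa^q$ with $\sigma(b_ib_j')=\delta_{ij}$. Applying $\sigma(b_j'\cdot)$ to a relation $\sum b_ig_i^q=0$ gives $g_j=0$. So $f$ is separable, and $\KK\otimes_\kappa\bar\kappa=\KK\bar\kappa$ is a field. As in \cite{Eji19}, we obtain a relative splitting:
\[\bar\sigma(g\lambda)=\sum_i\sigma(b_i'g)\,(b_i\lambda)^{1/q}\qquad(g\in\KK,\ \lambda\in\bar\kappa).\]
This is a $q^{-1}$-linear map of $\KK\bar\kappa$ with $\bar\sigma(1)=1$. On a chart we put $\bar\phi=\bar\sigma(s^{-1}\cdot)$. For $\lambda\in\kappa^{\rm perf}$ we have $\Tr\bar\sigma(g\lambda)=\sum\sigma(b_i'g)\sigma(b_i\Tr\lambda)=\sigma(g\Tr\lambda)$. That is,
\begin{equation}\label{eq:commute}
\Tr\circ\,\bar\sigma=\sigma\circ\Tr\quad\text{on }\KK\kappa^{\rm perf}.
\end{equation}

\begin{proposition}\label{prop:criteria}
\begin{enumerate}
\item If $f$ is almost holomorphic, then $\sigma(\kappa)\subseteq\kappa$, and so $f$ is separable.
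\item If $f$ is separable and $Z$ is not uniruled, then $f$ is crepant.
\item If $X$ is an admissible cover of a smooth variety and $Z$ is not uniruled, then $f$ is almost holomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $\kappa=H^0(X_\eta,\cO)$.

(2) Let $\cF=\ker df$, and let $C\subseteq X$ be a general complete intersection curve. Then $f(C)$ lies in the smooth locus of $Z$, and $K_Z\cdot f_*C\ge0$ by the theorem of Miyaoka--Mori \cite[II.5.8]{Kol}. As $\cT_X/\cF$ is a subsheaf of full rank of $f^*\cT_Z$, its degree is at most zero. So $X[\kappa^{1/p}]=X^\cF$ is crepant over $X$ by Proposition \ref{prop:JLR}. By Lemma \ref{lem:covers} we may iterate.

(3) By purity and the topological invariance of the \'etale site, $X$ is universally homeomorphic to a smooth variety. So we may assume that $X$ is smooth. The exceptional locus of the normalized graph over $X$ is then divisorial. Each of its components is covered by rational curves contracted in $X$ \cite[VI.1.2]{Kol}. These curves are not contracted in $Z$, so no component dominates $Z$.
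\end{proof}

Point (2) of the next statement is a variant of \cite[Theorem 6.3]{PZ}.

\begin{proposition}\label{prop:crepant}
Let $f$ be a crepant fibration. Then:
\begin{enumerate}
\item $f$ is almost holomorphic;
\item the geometric generic fiber, with $\bar\sigma$ and the restrictions of $\Theta$ and $N$, is as in Setting \ref{set};
\item for a vertical prime divisor $P$, the map $\bar\phi$ preserves the integral closure $\bar\cO_P$ of $\cO_{X,P}$ in $\KK\bar\kappa$;
\item $\Theta$ has no vertical components.
\end{enumerate}
\end{proposition}

\begin{proof}
In Steps 1--3 we assume that $\sigma(\kappa)\subseteq\kappa$. For a chart $\sA$, let $\sA_\infty$ be its integral closure in $\KK\kappa^{\rm perf}$.

\emph{Step 1: points (3) and (4).} By \eqref{eq:commute}, $\Tr(h\bar\phi(g))=\phi(\Tr(h^qg))\in\sA$ for $g,h\in\sA_\infty$. As $f$ is crepant, \eqref{eq:dual} gives $\bar\phi(\sA_\infty)\subseteq\sA_\infty$.

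Let $P$ lie over $D\subseteq Z$, and let $\bar\cO_D$ be the integral closure of $\cO_{Z,D}$ in $\bar\kappa$. The ring $\sA'=(\sA_\infty)_P\cdot\bar\cO_D$ is preserved by $\bar\phi$. After a finite extension of $\kappa$, the normalized base change of $f$ is smooth at the generic points of the divisors over $P$ \cite[Lemma 2.13]{dJ}. So $\bar\cO_P$ is a finite $\sA'$-module, and the conductor $\mathfrak c$ of $\sA'\subseteq\bar\cO_P$ is non-zero. For $c\in\mathfrak c$ and $g\in\bar\cO_P$ we have $g\bar\phi(c)=\bar\phi(g^qc)\in\sA'$, so $\bar\phi(\mathfrak c)\subseteq\mathfrak c$. Then $c\bar\phi(g)=\bar\phi(c^qg)\in\mathfrak c$. Hence $\bar\phi(g)$ is almost integral, and it lies in $\bar\cO_P$. This proves (3).

Suppose $P\subseteq\operatorname{Supp}\Theta$, and let $x$ and $t$ be uniformizers at $P$ and $D$. The first paragraph then applies to $\sigma(x^{-1}\cdot)$ near $P$. It shows that $\bar\sigma(t^{-1/q^j})=t^{-1/q^{j+1}}$ is regular at $P$ for $j\gg0$, which is absurd.

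\emph{Step 2: for $0\ne c\in\sA$, the module $J=\bigcup_j\kappa^{\rm perf}\cdot\bar\phi^j(c\sA)$ contains $1$.} The union is increasing, since $\bar\phi(sg^q)=g$. It is a submodule of the normalization of $\sA\kappa^{\rm perf}$, hence finitely generated. So $J$ is defined over $\kappa^{1/Q}$ for some $Q=q^j$. It is therefore preserved by the $\KK\kappa^{1/Q}$-linear map $\Tr_Q$ that sends $\lambda\in\kappa^{\rm perf}$ to $\Tr(\lambda^Q)^{1/Q}$. We have $\Tr_Q\circ\,\bar\phi^j=\bar\phi^j\circ\Tr$. By \eqref{eq:commute} and \eqref{eq:SFR}, for $l\gg0$,
\[J\supseteq\Tr_Q\bar\phi^{j+l}(c\sA)=\bar\phi^j\phi^l(c\sA)=\bar\phi^j(\sA)\ni1 .\]
Consequently, every ring between $\sA\bar\kappa$ and its normalization that is preserved by $\bar\phi$ is strongly $F$-regular, and hence normal. This applies to $\sA_\infty\bar\kappa$. If $f$ is almost holomorphic, it also applies to the affine pieces of the geometric generic fiber, which gives (2).

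\emph{Step 3: point (1).} Let $F_z$ be the normalization of the closure of the fiber over a general closed point $z$. By Step 2 and the openness of strong $F$-regularity \cite[Theorem B]{PSZ}, $F_z$ is strongly $F$-regular with respect to the specialization of $\bar\phi$. Let $y\in F_z$ map to $x\in\Spec\sA$. The image of $\sA$ in $\cO_{F_z}$ contains the conductor. Hence $g\in\sA$ vanishes on $F_z$ if and only if $\bar\phi^j(gh)$ vanishes at $y$ for all $j$ and all $h\in\sA$. But $\bar\phi^j(gh)^{q^j}\in\sA$ by Step 1, so this condition depends only on $x$. Thus the closures of two different general fibers are disjoint.

\emph{Step 4: the general case.} By Proposition \ref{prop:criteria}(1), it is enough to prove point (1). For this we may replace $X$ by $X[\kappa^{1/p^l}]$ with $l\gg0$. Then the generic fiber $W$ of the normalized graph is geometrically normal, and the finitely many prime divisors of $W$ that are not divisors of $X$ are geometrically reduced.

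Choose a non-zero $\kappa$-linear map $t\colon\kappa^{1/q}\to\kappa$, and write $\Tr=(1\otimes t)(h\,\cdot)$ on $\KK\otimes\kappa^{1/q}$. Along the divisors of $W$ that come from $X$, both $\Tr$ and $1\otimes t$ generate the dual module, so $h$ is a unit there. Along the other divisors $h$ cannot vanish, as $(1\otimes t)(h)=1$. So $h$ has no zeros on the proper normal variety $W\otimes\kappa^{1/q}$, and it is constant. Hence $\sigma(\kappa)=\Tr(\kappa^{1/q})\subseteq\kappa$, and Step 3 applies.
\end{proof}

\section{Semistability of the direct images}\label{sec:semistable}

\begin{setting}\label{set:fibration}
Let $f$ be a crepant fibration with $0<\dim Z<n$. Choose a finite normal extension $\kappa'/\kappa$ such that the map from $X[\kappa']$ to the normalization of $Z$ in $\kappa'$ is smooth on a big open subset $U$ of the smooth locus \cite[Lemma 2.13]{dJ}. We denote this smooth map, onto its image, by $f\colon U\to Z^\circ$. For a Cartier divisor $D$ on $X$, put $\cV(D)=f_*\cO_U(D)$. Fix an ample Cartier divisor $L$ on $X$ such that, on the geometric generic fiber, the section ring of $L$ is generated in degree one and $\Fr^e_*\cO(qL)$ is globally generated.
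\end{setting}

The generic stalk of $\cV(D)$ is $H^0(X_\eta,D)\otimes\kappa'$. The sheaf is coherent at a codimension one point of $Z^\circ$. Indeed, after base change to the completed local ring, $U$ is integral with non-empty special fiber. So we obtain an adically separated submodule of a finite dimensional vector space, and such a module is finitely generated. Since sections extend over subsets of codimension two, $\cV(D)$ is coherent and reflexive. Over a big open set, its formation commutes with enlarging $\kappa'$.

By Proposition \ref{prop:crepant}(3), for $Q=q^j$ the map $\bar\sigma^j$ induces a linear map
\begin{equation}\label{eq:trace}
\cV\big(QD+(Q-1)N\big)\longrightarrow\Fr^{ej*}\cV(D).
\end{equation}
Its restriction to $\cV(QD)$ is already surjective, because $\bar\sigma(g^q)=g$.

A \emph{good curve} is a non-constant map $C\to Z^\circ$ from a smooth projective curve, whose image contains a very general point and along which all the $\cV(lL+j(q-1)N)$ are locally free. Outside a countable union of closed subsets of codimension two, every closed point of $Z^\circ$ is joined to a given very general point by a good curve. One takes a very general complete intersection in $X[\kappa']$ through preimages of the two points.

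\begin{proposition}\label{prop:semistable}
For a good curve $C$, put $E(D)=\cV(D)|_C$. Then $E(mL)$ is strongly semistable of slope $m\,\mu(E(L))$ for every $m\ge1$.
\end{proposition}

\begin{proof}
Let $b=L_{\min}(E(L))$, and let $F$ be the fiber over the geometric generic point of $C$.

\emph{Step 1: for $D=lL+j(q-1)N$ with $l\geq1$ and $j\geq0$, we have $L_{\min}(E(D))\ge lb$.} Fix a power $Q_0>1$ of $q$, and write $Q_0D=(Q_0l-1)L+M$. Then $M$ is ample, as $N$ is nef. For a large power $Q$ of $q$, the multiplication map
\[E(L)^{\otimes Q(Q_0l-1)}\otimes H^0(X,QM)\longrightarrow E(QQ_0D)\]
is generically surjective, by Serre vanishing for the closed embedding $F\subseteq F\times X$. Composing with \eqref{eq:trace} gives $QQ_0L_{\min}(E(D))\ge Q(Q_0l-1)b$. Now let $Q_0\to\infty$.

\emph{Step 2: $L_{\max}(E(mL))\le mb$.} After replacing $C$ by a Frobenius cover, $E(mL)$ has a strongly semistable subbundle $W$ of slope $L_{\max}(E(mL))$. Let $c\in H^0(F,mL)$ be a non-zero element of its geometric generic fiber. By Proposition \ref{prop:crepant}(2) and \cite[Theorem B]{PSZ}, there is $j$ such that
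\[\bar\sigma^j(c\,\cdot)\colon\Fr^{ej}_*\cO_F\big((q^j-1)N-mL\big)\to\cO_F\]
is surjective. Twist this map by $q^iL+(q^i-1)N=L+(q^i-1)(L+N)$. For $i\gg0$ it becomes surjective on global sections. Compose with the surjection $\bar\sigma^i$ onto $H^0(F,L)$, and put $Q=q^{i+j}$. We find that
\[W\otimes E\big((Q-m)L+(Q-1)N\big)\longrightarrow\Fr^{e(i+j)*}E(L)\]
is generically surjective. By Step 1, $L_{\max}(E(mL))+(Q-m)b\le Qb$.

The two steps give $L_{\max}(E(mL))\le mb\le L_{\min}(E(mL))$.
\end{proof}

\section{The structure group}\label{sec:group}

We stay in Setting \ref{set:fibration}. Let $F$ be the fiber over a very general closed point $z_0$, with its splitting $\sigma_F$, and let $\sR=\bigoplus_mH^0(F,mL)$. Choose $m_0\ge q$ bounding the degrees of a generating set of relations of $\sR$.

Let $\mathcal M$ be the scheme parametrizing quotients $\Sym^m\sR_1\to\mathsf Q_m$ of dimension $\dim\sR_m$, for $2\le m\le m_0$, together with a linear map $\mathsf Q_q\to\Fr^{e*}\sR_1$. The pair $(\sR,\sigma_F)$ defines a point $o\in\mathcal M$. Let $G\subseteq\mathrm{GL}(\sR_1)$ be its stabilizer group scheme. It acts on $\sR$ and on $F$, and the kernel of its action on $F$ is the group $\mathbb G_m$ of scalars.

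The Tannakian argument below is used for a similar purpose in \cite{Zha}.

\begin{proposition}\label{prop:torsor}
After replacing $Z^\circ$ by a big open subset, there is a $G$-torsor $I\to Z^\circ$ with $\bigoplus_m\cV(mL)\cong\sR\times^GI$. Its generic fiber descends to a $G$-torsor $I_\eta$ over $\kappa$.
\end{proposition}

\begin{proof}
On a good curve, $\Sym^m\cV(L)\to\cV(mL)$ is a generically surjective map of semistable bundles of the same slope, so it is surjective. Hence it is surjective in codimension one. We shrink $Z^\circ$ so that it is a surjection of vector bundles for $m\le m_0$. Together with \eqref{eq:trace}, this gives an equivariant map from the frame bundle of $\cV(L)$ to $\mathcal M$. So each closed point of $Z^\circ$ determines an orbit.

This orbit is constant along a good curve $C$. Indeed, after a finite cover of $C$ we may twist the $E(mL)$ by the powers of one line bundle, so that they become numerically flat. Numerically flat bundles form a Tannakian category \cite{Lan11}. The fiber functors at two closed points are isomorphic on the subcategory generated by the twist of $E(L)$. Such an isomorphism respects symmetric powers, the subobject $\Fr^{e*}E\subseteq\Sym^qE$, and all our maps.

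So the constructible set of points with orbit $\mathrm{GL}(\sR_1)/G$ contains a big open set, to which we restrict. The frame bundle is reduced, so it maps to this orbit as a scheme. The preimage $I$ of $o$ is then a $G$-torsor. By the choice of $m_0$ we obtain a map of algebras $\sR\times^GI\to\bigoplus\cV(mL)$. In each degree it is surjective in codimension one, between reflexive sheaves of equal rank, hence an isomorphism. At the generic point, the definition of $I$ makes sense over $\kappa$.
\end{proof}

\begin{proposition}\label{prop:diagonalizable}
The identity component $G^0$ is diagonalizable. If $N=0$, then $G/\mathbb G_m$ is finite.
\end{proposition}

\begin{proof}
View $\sigma_F$ as a linear map $\Fr^e_{F/k*}\cO_F\to\cO_{F^{(q)}}$. By the choice of $L$, such a map is determined by its values on $\sR_q$, also after base change to any $k$-algebra. So $\sigma_F$ is $G$-equivariant.

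Suppose $\alpha_p\subseteq G$. It acts on $k(F)$ through a derivation $\partial\ne0$ with $\partial^p=0$, and it acts trivially on $F^{(q)}$. Hence $\sigma_F\circ\partial=0$. Choose $g$ with $\partial g\neq0$ and $\partial^2g=0$. Then $\partial(g/\partial g)=1$, which contradicts $\sigma_F(1)=1$. A connected affine algebraic group scheme that does not contain $\alpha_p$ is diagonalizable \cite[IV, \S3, 3.7]{DG}.

If $N=0$, then $(F,\Theta|_F)$ is klt with numerically trivial log canonical class. So it has finitely many polarized automorphisms \cite[Proposition 10.1]{PZ}.
\end{proof}

\section{Splitting of crepant fibrations}\label{sec:splitting}

\begin{theorem}\label{thm:splitting}
Let $f$ be a crepant fibration with very general fiber $(F,\Theta_F)$. Then there are a finite extension $\lambda/\kappa$ such that $\pi\colon Y=X[\lambda]\to X$ is admissible, a semi-abelian variety $S$ whose maximal torus $T$ acts on $(F,\Theta_F)$, and a $K$-trivial model $Z'$ of $\lambda$ with a morphism to $A=S/T$, such that
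\[(Y,\pi^*\Theta)\cong\big((F,\Theta_F)\times^TS\big)\times_AZ' .\]
If $N=0$, then $T$ is trivial.
\end{theorem}

\begin{proof}
The cases $\dim Z=0$ and $\dim Z=n$ are trivial, so we are in Setting \ref{set:fibration}. We enlarge $\kappa'$ freely.

\emph{Step 1: removing the components of $G$.} Let $\lambda$ be the residue field of a point of $I_\eta/G^0$, and assume $\lambda\subseteq\kappa'$. We claim that $X[\lambda]\to X$ is quasi-\'etale.

Let $D\subseteq Z^\circ$ be a prime divisor. The algebra $\bigoplus\cV(mL)\otimes k(D)$ is a domain by Proposition \ref{prop:torsor}, and it embeds into the product of the rings of sections on the components of $f^{-1}(D)$. So it embeds into one factor. As $L$ is ample on $X[\kappa']$, there is only one component $P$.

Let $\gamma\in\operatorname{Aut}(\kappa'/\kappa)$ fix $P$ pointwise. It acts trivially on $L|_P$, hence on $\cV(L)\otimes k(D)$, hence on the restriction of $I$ to the generic point of $D$. So it preserves the components of the split cover $I/G^0$, which means that it acts trivially on $\lambda$. Thus all inertia groups of divisors are trivial in $\operatorname{Gal}(\lambda/\kappa)$, as claimed.

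\emph{Step 2: the weight decomposition.} Let $\Lambda$ be the character group of $G^0$. Let $|\chi|\in\mathbb Z$ be the restriction of $\chi$ to the scalars, and let $\Lambda_0$ be the kernel of $|\cdot|$. Over $\lambda$ the torsor reduces to $G^0$, so
\[\cV(mL)=\bigoplus_{|\chi|=m}\sR_\chi\otimes\cN_\chi,\qquad H^0(X_\eta,mL)\otimes\lambda=\bigoplus_{|\chi|=m}\sR_\chi\otimes\lambda_\chi .\]
Here the $\cN_\chi$ are line bundles and the $\lambda_\chi$ are lines over $\lambda$, both multiplicative in $\chi\in\Lambda$.

For non-zero $r\in\sR_\chi$ and $u\in\lambda_\chi$, let $\dv(u)$ be the vertical part of the divisor of the rational section $r\otimes u$ on $X[\lambda]$. Its pullback to $U$ is the divisor of $u$ as a section of $f^*\cN_\chi$. So it does not depend on $r$, and it extends additively to all $\chi\in\Lambda$. Let $D_\chi$ be its class. If the $r_i$ form a basis of weight vectors of $\sR_m$ and $P$ is a vertical prime divisor, then
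\begin{equation}\label{eq:regular}
\sum r_i\otimes u_i\text{ is regular along }P\iff\dv(u_i)\ge0\text{ along }P\text{ for all }i .
\end{equation}
All this remains true when $\lambda$ is enlarged.

\emph{Step 3: the classes $D_\chi$ for $\chi\in\Lambda_0$.} The differences of the weights of $\sR_1$ generate $\Lambda_0$. By Proposition \ref{prop:semistable}, $\cN_\chi$ therefore has degree zero on every good curve. By Lemma \ref{lem:Weil}, a multiple of $D_\chi$ lies in $\Pic^0(X[\lambda])$, and it is trivial on $F$.

Let $A^\vee$ be the reduced identity component of $\ker(\Pic^0X[\lambda]\to\Pic F)$, and let $a\colon X[\lambda]\to A$ be the corresponding morphism. It contracts $F$, hence the generic fiber, by the rigidity lemma. Since $A^\vee(k)$ is divisible, there is a homomorphism $\chi\mapsto\cP_\chi$ from $\Lambda_0/\mathrm{torsion}$ to $\Pic^0(A)$ such that all $D_\chi-a^*\cP_\chi$ are torsion. It defines an extension $S$ of $A$ by the torus $T$ with character group $\Lambda_0/\mathrm{torsion}$. This torus is contained in $G/\mathbb G_m$, so it acts on $(F,\Theta_F)$. It is trivial if $N=0$, by Proposition \ref{prop:diagonalizable}.

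The above torsion classes are represented by vertical divisors, and a function with vertical divisor lies in $\lambda$. So we can kill them by successively adjoining to $\lambda$ roots of prime order. These covers are admissible by Lemma \ref{lem:covers}(3). We may now assume that $D_\chi\sim a^*\cP_\chi$ on $Y=X[\lambda]$ for all $\chi\in\Lambda_0$. As $k^\times$ is divisible, the isomorphisms can be chosen multiplicatively in $\chi$.

\emph{Step 4: the Segre product.} Fix $\chi_1$ with $|\chi_1|=1$. For an affine open set $V\subseteq A$ meeting $a(Y)$, put
\[\mathcal B_m(V)=\{u\in\lambda_{m\chi_1}\mid\dv(u)\ge0\text{ on }a^{-1}V\}.\]
A trivialization of $S$ over $V$ gives elements $u_\chi\in\lambda_\chi$, multiplicative in $\chi\in\Lambda_0$, with $\dv(u_\chi)=0$ on $a^{-1}V$. By \eqref{eq:regular}, they yield an isomorphism
\[\bigoplus_mH^0(a^{-1}V,mL)\cong\bigoplus_m\sR_m\otimes_k\mathcal B_m(V).\]
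The left side is a finitely generated algebra. Evaluation at a point of $F$ exhibits $\mathcal B(V)$ as a quotient of it. So $Z'=\Proj_A\mathcal B$ is a projective variety with function field $\lambda$, and $a^{-1}V\cong F\times Z'_V$. A change of trivialization acts through $T$. Hence $Y\cong(F\times^TS)\times_AZ'$.

The torsor $I$ identifies the splitting of the generic fiber with $\sigma_F$, and $\pi^*\Theta$ has no vertical components. So the boundary is as stated. It follows that $K_{Y/Z'}+\pi^*\Theta$ is the pullback of the class in $\Pic^0(A)_\QQ$ given by a rational character of $T$. Therefore $K_{Z'}\equiv0$. Finally, $Z'$ is globally $F$-split and strongly $F$-regular, because $Y$ is so and $Y\to Z'$ is Zariski locally trivial.
\end{proof}

As $T$ is connected, it preserves each component of $\Theta_F$. So the same description holds for every divisor supported on $\pi^*\Theta$, and in particular for $\pi^*\Delta$. Together with Proposition \ref{prop:criteria}(2), this proves Theorem \ref{thm:splitting_intro}.

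\section{Rational chain connectedness}\label{sec:rcc}

\subsection{Restriction to curves}

We need curves that nearly compute the strong slopes of a sheaf, and we use preimages of rational curves. Replacing $H$ by a multiple, fix a finite separable morphism $\rho\colon X\to\PP^n$ of degree $d$ with $H=\rho^*\cO(1)$. Let $B$ be the projective space of $(n+1)$-tuples of binary forms of degree $a$. For $b\in B$ very general, put $C_b=X\times_{\PP^n}\PP^1$. This is a reduced curve of class $aH^{n-1}$ that avoids any given subset of codimension two.

\begin{lemma}\label{lem:restriction}
Let $\cG$ be a torsion-free sheaf on $X$, and let $\delta>\deg\cG^+$. Then for $a\gg0$,
\[\limsup_{\nu\to\infty}\,p^{-\nu}h^0(C_b,\Fr^{\nu*}\cG)<a\delta .\]
\end{lemma}

\begin{proof}
It suffices to bound the left side independently of $a$, for a reflexive semistable sheaf $E$ of slope $-\varepsilon<0$. Indeed, let $\cG_i$ be a Harder--Narasimhan factor of $\cG$. We apply this bound to the reflexive hull of $(\Fr^{\nu_0*}\cG_i)(-t)$, with $td/p^{\nu_0}$ slightly larger than $\max(\mu(\cG_i),0)$. Undoing the twist adds at most $a\rk(\cG_i)\,td/p^{\nu_0}$.

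Put $Q=p^\nu\gg0$. Write $E$ as the kernel of a map $\cO_X(c_1)^{r_1}\to\cO_X(c_2)^{r_2}$ with $c_1,c_2>0$, and choose inclusions $\cO(-c)^d\subseteq\rho_*\cO_X\subseteq\cO(c)^d$. Applying $\rho_*\Fr^{\nu*}$ gives a map on $\PP^n$,
\[\cO(m_1)^{dr_1}\to\cO(m_2)^{dr_2},\qquad m_1=Qc_1-c,\quad m_2=Qc_2+c .\]
Its kernel $\cE$ is a subsheaf of $\rho_*(\Fr^{\nu*}E)^{\vee\vee}$. Hence $\mu_{\max}(\cE)\le-Q\varepsilon/d$ by Proposition \ref{prop:JLR}. Moreover, $h^0(C_b,\Fr^{\nu*}E)-h^0(\PP^1,b^*\cE)$ is bounded independently of $Q$.

Let $\mathrm{ev}\colon\PP^1\times B\dashrightarrow\PP^n$ be the evaluation map, which has bidegree $(a,1)$. Let $V$ be the direct image on $B$ of the reflexive sheaf $\mathrm{ev}^*\cE$. It has rank $h^0(\PP^1,b^*\cE)$. It is the kernel of a map from $\cO_B(m_1)^{dr_1(am_1+1)}$ to a sum of copies of $\cO_B(m_2)$. So $\deg V\ge-c'(a+1)Q^2$, with $c'$ independent of $a$ and $Q$. It is thus enough to prove
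\begin{equation}\label{eq:slopeV}
\mu_{\max}(V)\le(a+1)\mu_{\max}(\cE),
\end{equation}
for then $\rk V\le c'dQ/\varepsilon$.

Let $W\subseteq\mathrm{ev}^*\cE$ be the image of the maximal destabilizing subsheaf of $V$. Write $r=\rk W$ and $\det W=\cO(u,v)$. Restricting to the general fibers of the two projections shows that $u\ge0$ and $v\ge r\mu_{\max}(V)$. Put $\cE'=(\bigwedge^r\cE)^{\vee\vee}$. Semistable sheaves on $\PP^n$ are strongly semistable, so $\mu_{\max}(\cE')\le r\mu_{\max}(\cE)$.

The graph of $\mathrm{ev}$ is the bundle of lines of a vector bundle $\mathcal K$ on $\PP^n\times\PP^1$, with
\[0\to\cO(0,-1)^{a(n+1)}\to\mathcal K\to\cO(-1,a)\to0 .\]
Its exceptional divisor over $\PP^1\times B$ has class $(-1,a,1)$. The map $\det W\to\mathrm{ev}^*\cE'$ has a pole of some order $l$ along this divisor. So it gives a non-zero section of
\[\big(\cE'(-l)\boxtimes\cO(al-u)\big)\otimes\Sym^{l-v}\mathcal K^\vee .\]
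The symmetric power is filtered by sums of the line bundles $\cO(i,\,l-v-(a+1)i)$. So for some $i$ we have $H^0(\cE'(i-l))\ne0$ and $u+v\le(a+1)(l-i)$. Therefore $v\le(a+1)\mu_{\max}(\cE')$, which gives \eqref{eq:slopeV}.
\end{proof}

The next proof uses the relative bend-and-break of \cite{KMM}.

\begin{proposition}\label{prop:bend}
Let $g\colon X\dashrightarrow M$ be an almost holomorphic fibration such that every rational curve meeting a very general fiber is contained in it. Then $\cT_X^+\subseteq\ker dg$.
\end{proposition}

\begin{proof}
Put $\cG=\ker dg$, and suppose that $\cT_X^+\not\subseteq\cG$. Then $\deg\cG^+<\deg\cT_X^+=\deg\cT_X$. By Lemma \ref{lem:restriction}, some normalized component $C$ of a curve $C_b$ satisfies
\[\lim_\nu p^{-\nu}h^0(C,\Fr^{\nu*}\cG)<\deg\cT_X|_C .\]
Let $u\colon C\to X$ be the composition with the $\nu$-th Frobenius, for $\nu\gg0$. Choose $c\in C$ with $x=u(c)$ very general. The deformations of $u$ with $c\mapsto x$ have dimension at least $\deg u^*\cT_X-n\cdot\mathrm{genus}(C)$ \cite[II.1.7]{Kol}. Those that also fix $g\circ u$ have dimension at most $h^0(u^*\cG)$, which is smaller.

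So there are a smooth projective curve $B'$ and a rational map $C\times B'\dashrightarrow X$ sending $\{c\}\times B'$ to $x$, whose composition with $g$ does not factor through $C$. By the rigidity lemma, this composition is undefined at a point of $\{c\}\times B'$. Resolve both maps by blowing up points. The exceptional curves over that point map to a connected union of rational curves through $x$. This union lies in the fiber of $g$ through $x$, so it is contracted in $M$. That contradicts the indeterminacy.
\end{proof}

\subsection{The positive part of the tangent sheaf}

The counting argument below goes back to Bogomolov--McQuillan \cite{BM} and Bost \cite{Bos}.

\begin{proposition}\label{prop:algebraic}
Assume that $r=\rk\cT_X^+$ is maximal among all crepant purely inseparable covers of $X$. Then there is a crepant fibration $f$ with $\ker df=\cT_X^+$.
\end{proposition}

\begin{proof}
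We may assume that $0<r<n$. Put $\cF=\cT_X^+$ and $Y_1=X^\cF$. This is a crepant cover, and in \eqref{eq:foliation} the sheaf $\cH$ is semistable of degree zero. We have $\deg\cT_{Y_1}^+=\deg\cT_{Y_1}=\deg\pi^*\cF$, so the image of $\cT_{Y_1}^+$ in $\pi^*\cF$ has at least this degree. All slopes of $\pi^*\cF$ are positive, so $\cT_{Y_1}^+\to\pi^*\cF$ is surjective in codimension one. By the maximality of $r$ it is an isomorphism there. Thus $\cT_{Y_1}=\cT_{Y_1}^+\oplus\cH$.

Iterating, we obtain crepant covers $Y_l\to X$. The fields $\KK_l=k(Y_l)^{p^l}$ decrease, contain $\KK^{p^l}$, and have index $p^{lr}$ in $\KK$. Let $X_l$ be the Frobenius twist of $Y_l$ with function field $\KK_l$. By the above splittings, each $X_l\to X_{l+1}$ induces an isomorphism on $\cT/\cT^+$ in codimension one. Hence $\Omega_{X/X_l}=\cF^\vee$ on a big open set. There, the algebra $\mathcal J_l=\cO_X\otimes_{\cO_{X_l}}\cO_X$ is locally $\cO_X[t_1,\dots,t_r]/(t_i^{p^l})$. Its diagonal ideal $\mathcal I$ has $\mathcal I^j/\mathcal I^{j+1}=\Sym^j\cF^\vee$ for $j<p^l$.

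Let $\mathcal S$ be the subsheaf of $(\mathcal J_l/\mathcal I^{p^l})\otimes\mathrm{pr}_2^*\cO(mH)$ generated by $H^0(X,mH)$. Let $r_j$ be the ranks of the graded pieces of its induced filtration, so that $r_j\le\binom{j+r-1}{r-1}$. Then
\[0\le\deg\mathcal S\le\sum_jr_j\big(mH^n-j\mu_{\min}(\cF)\big).\]
So at least half of the rank of $\mathcal S$ comes from indices $j\le2mH^n/\mu_{\min}(\cF)$. Hence $\rk\mathcal S\le cm^r$, with $c$ independent of $l$ and $m$. Since $\mathcal J_l/\mathcal I^{p^l}$ surjects onto $\mathcal J_{l'}$ for $l\gg l'$, the span of $H^0(X,mH)\subseteq\KK$ over any $\KK_{l'}$ has dimension at most $cm^r$.

Put $\kappa=\bigcap\KK_l$. Finitely many elements that are linearly dependent over each member of a decreasing chain of fields are dependent over its intersection. So the above bound also holds over $\kappa$, and $\operatorname{trdeg}(\KK/\kappa)\le r$.

We have $\KK^p\KK_{l+1}=\KK_1$, so by counting degrees $\KK^p$ and $\KK_{l+1}$ are linearly disjoint over $\KK_l^p$. By the same remark on chains, $\KK^p$ and $\kappa$ are linearly disjoint over $\kappa^p$. Thus $\KK/\kappa$ is separable. An element separably algebraic over $\kappa$ lies in every $\KK_l$, so $\kappa$ is algebraically closed in $\KK$. Finally, $\KK^{p^l}\kappa\subseteq\KK_l$ has index at most $p^{lr}$ in $\KK$, so the two fields are equal. That is, $X[\kappa^{1/p^l}]=Y_l$.
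\end{proof}

\begin{theorem}\label{thm:rcc}
There is an admissible cover $\pi\colon Y\to X$ with
\[(Y,\pi^*\Theta)\cong\big((R,\Theta_R)\times^TS\big)\times_AZ',\]
where $Z'$ is $K$-trivial, $R$ is rationally chain connected and as in Setting \ref{set}, and $S$, $T$, $A$ are as in Theorem \ref{thm:splitting}. If $\Theta=0$, then $R$ is a point.
\end{theorem}

\begin{proof}
We may assume that $X$ is as in Proposition \ref{prop:algebraic}. Apply Theorem \ref{thm:splitting} to the resulting fibration, and call its fiber $R$. If $\Theta=0$, then $\cT_X^+=0$ and $R$ is a point. It remains to prove that $R$ is rationally chain connected.

The map $\cT_{Y/Z'}\to\pi^*\cT_X^+$ is generically an isomorphism, and both sheaves have degree $\deg\cT_Y$. So it is an isomorphism in codimension one, and $\cT_{Y/Z'}\subseteq\cT_Y^+$.

Let $h\colon R\dashrightarrow M$ be the maximal rationally chain connected fibration \cite[IV.5.2]{Kol}. It is almost holomorphic, and every rational curve meeting a very general fiber is contained in it. In particular $h$ is $T$-invariant, so it induces an almost holomorphic fibration $g\colon Y\dashrightarrow M$. A rational curve on $Y$ lies in a fiber of $Y\to A$, which is the product of $R$ with a subscheme of $Z'$. Hence $g$ satisfies the hypothesis of Proposition \ref{prop:bend}. It follows that $dh=0$. But $h$ is separable by Proposition \ref{prop:criteria}(1), so $M$ is a point.
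\end{proof}

\section{The decomposition theorem}\label{sec:decomposition}

Now $k$ is any algebraically closed field of characteristic $p$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start from Theorem \ref{thm:rcc}. Since $Y\to Z'$ is locally trivial, admissible covers of $Z'$ induce admissible covers of $Y$. By the weak decomposition \cite[Theorem 1.13]{PZ}, we may assume that $Z'=B\times V$, with $B$ abelian and $V$ $K$-trivial with $\widehat q(V)=0$. The invariant $\widehat q$ is unchanged by admissible covers \cite[Proposition 11.3]{PZ}.

Choose an admissible cover $V_1\times\dots\times V_s$ of $V$ with the largest possible number of positive dimensional factors. Each $V_i$ is $K$-trivial with $\widehat q(V_i)=0$. Suppose that an admissible cover of $V_i$ has a crepant fibration over a base of intermediate dimension. Then Theorem \ref{thm:splitting}, with $N=0$, splits a further cover into two factors, against the choice of $s$. So each $V_i$ is primitive.

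The morphism $B\times\prod V_i\to A$ factors through $B$, and we replace $S$ by its pullback to $B$. This is the required decomposition. If $K_X+\Delta\equiv0$, then $T$ is trivial by Theorem \ref{thm:splitting}. If $k=\overline{\mathbb F}_p$, the extension $S$ splits after an isogeny of $B$, which is an admissible cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Apply Theorem \ref{thm:main} with $\Delta=0$. Suppose that an admissible cover $V'$ of $V_i$ dominates a non-uniruled variety $Z$ with $0<\dim Z<\dim V_i$. Replacing $k(Z)$ by its algebraic closure in $k(V')$, we may assume that this map is a fibration. The product of $V'$ with the other factors is an admissible cover of $X$. So by Proposition \ref{prop:criteria}(3) the fibration is almost holomorphic. By points (1) and (2) of the same proposition it is crepant. This contradicts the primitivity of $V_i$.

A weakly ordinary $X$ with $K_X\sim0$ is globally $F$-split \cite[Remark 1.5]{PZ} and has $\Theta=0$. In that case $R$ is a point and $T$ is trivial.
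\end{proof}

The primitive factors are determined by the fibrations of the product.

\begin{proposition}
Let $Y=B\times\prod V_i$, with $B$ abelian and the $V_i$ primitive. Every crepant fibration $f$ of $Y$ is birational to a projection onto $(B/B')\times\prod_{i\in I}V_i$, for an abelian subvariety $B'$ and a subset $I$.
\end{proposition}

\begin{proof}
Let $F\times Z'\to Y$ be the cover given by Theorem \ref{thm:splitting}. The norm $D$ of the pullback of an ample divisor on $Z'$ is semi-ample, and the fibration it defines is birational to $f$. As the $V_i$ have trivial Albanese variety, $D$ is a sum of pullbacks of semi-ample divisors on the factors. So $f$ is a product of fibrations of the factors, and each of them is crepant. Those of the $V_i$ are constant or birational, and that of $B$ is a quotient map.
\end{proof}

\end{document}
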